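\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage[leqno]{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{openproblem}[thm]{Open Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sub}{\mathcal{S}}

\begin{document}
\title[Absolutely minimizing extensions into injective spaces]{Absolutely minimizing Lipschitz extensions with values in trees and injective metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Naor and Sheffield proved that a Lipschitz map from a closed subset of a locally compact length space into a finite metric tree has a unique absolutely minimizing Lipschitz extension (AMLE). They conjectured that local compactness is unnecessary, and that the target may be any bounded $\R$-tree.

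We prove that every bounded Lipschitz map into an injective metric space has an AMLE, with no compactness assumption on either space. The first part of the conjecture is true, and so is the existence assertion in the second. The uniqueness assertion is false, even for a compact domain and a compact $\R$-tree. We show that it becomes true for every complete $\R$-tree if the extension is required to minimize the supremum of its local Lipschitz constant, as in Aronsson's variational problem. This stronger minimality and the uniqueness both come from a finite difference inequality, obtained by maximizing over balls.

Finally, we show that boundedness cannot be omitted: there is a Lipschitz map into the union of three rays which has no AMLE.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the extension of a Lipschitz map $g:Y\to Z$, defined on a closed subset $Y$ of a length space $X$, to a Lipschitz map $u:X\to Z$ such that
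\begin{equation}\label{eq:amle}
\Lip(u,\bar U)=\Lip(u,\partial U)\quad\mbox{for every open } U\subseteq X\setminus Y.
\end{equation}
Such a map is called an \emph{absolutely minimizing Lipschitz extension}, or AMLE, of $g$. For $Z=\R$ the theory is well developed. In Euclidean domains, existence is due to Aronsson \cite{Ar}, and uniqueness to Jensen \cite{Je}, who identified the AMLE with the viscosity solution of the infinity Laplace equation. Existence in length spaces was proved by Mil'man \cite{Mi} and Juutinen \cite{Ju}, and uniqueness for bounded data by Peres, Schramm, Sheffield, and Wilson \cite{PSSW}.

Much less is known for other targets. If $X$ is to be arbitrary, the natural assumption is that $Z$ is \emph{injective}, meaning that Lipschitz maps into $Z$ can always be extended without increasing the Lipschitz constant. Examples include $\ell_\infty$, complete $\R$-trees, and the injective hull of any metric space \cite{Is,Dr}. Naor and Sheffield \cite{NS} proved existence and uniqueness of the AMLE when $X$ is locally compact and $Z$ is a finite metric tree. They conjectured that local compactness can be dropped and that $Z$ can be any bounded $\R$-tree, and existence for general injective targets was left open. Hirn and Le Gruyer \cite{HLG} later constructed, for a broad class of extension problems, maps which are absolutely minimizing up to a prescribed error. Sheffield and Smart \cite{SS} studied a different notion of optimality for Euclidean targets. To our knowledge, the questions just described have remained open.

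Here we answer them. If $Z$ is injective and $g$ is bounded, then $g$ has an AMLE, for every length space $X$. If $g$ is unbounded, there may be no AMLE, even when $Z$ is a tree with a single branch point. The AMLE is unique when $g$ is bounded and $Z$ is a complete $\R$-tree whose branch points do not accumulate, but it need not be unique for a compact $\R$-tree. The reason is that \eqref{eq:amle} is, for such targets, strictly weaker than minimizing the supremum of the local Lipschitz constant on every open set. We prove that extensions with the stronger property exist for bounded data and all injective targets, and that they are always unique precisely when the target is an $\R$-tree.

Our approach is to construct a map $u$ whose distance from each point of $Z$ is an infinity subharmonic function on $X\setminus Y$. For finite trees this condition was introduced in \cite{NS}. We study it using the observation of Armstrong and Smart \cite{AS1,AS2} that the supremum of an infinity subharmonic function over $\ep$-balls is a subsolution of a finite difference equation. One can then move through $X$ in steps of size $\ep$ without decreasing the discrete slope. This yields the stronger minimality for every target, and a comparison theorem for every $\R$-tree. The same observation enters the uniqueness proof of \cite{NS}. The map $u$ itself is obtained by a version of Perron's method. Since $Z$ has no order, we minimize over families of upper bounds for the distance functions, and then use the halving argument from the fixed point theory of Sine \cite{Si} and Soardi \cite{So} (see also Baillon \cite{Ba}).

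Precise statements are given in the next section, which ends with a plan of the paper.

\section{Preliminaries and main results}\label{sec:two}

\subsection*{Notation}

Throughout, $(X,d)$ is a length space: $d(x,y)$ is the infimum of the lengths of paths from $x$ to $y$. We do not assume that $X$ is complete, separable, or locally compact. All paths are rectifiable. The set $Y\subseteq X$ is closed and nonempty, $\Omega:=X\setminus Y$, $(Z,\rho)$ is a metric space, and $g:Y\to Z$ is Lipschitz. We write $B(x,r)$ for the open ball in $X$.

The Lipschitz constant of a map $u$ on a set $E$ is $\Lip(u,E)$, and
\[
L(u,x):=\lim_{r\downarrow0}\Lip(u,B(x,r))
\]
is its \emph{local Lipschitz constant}, an upper semicontinuous function of $x$. We use two standard facts. First, if $u$ is Lipschitz, $\gamma$ is a path of length $\ell$ from $x$ to $y$, and $L(u,\cdot)\leq b$ at the interior points of $\gamma$, then
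\begin{equation}\label{eq:path}
\rho(u(x),u(y))\leq b\ell.
\end{equation}
Second, if $U$ is open, a map which is Lipschitz on $\bar U$ and on $X\setminus U$ is Lipschitz on $X$, because every path leaving $U$ meets $\partial U$.

\subsection*{Injective spaces and trees}

By a theorem of Aronszajn and Panitchpakdi \cite{AP}, $Z$ is injective if and only if it has the following property: if $a:Z\to\R$ satisfies
\begin{equation}\label{eq:admissible}
a(z)+a(z')\geq\rho(z,z')\quad\mbox{for all } z,z'\in Z,
\end{equation}
then there is a point $p\in Z$ with $\rho(p,z)\leq a(z)$ for every $z\in Z$. We call a function satisfying \eqref{eq:admissible} \emph{admissible}. Admissible functions are nonnegative.

An \emph{$\R$-tree} is a metric space in which any two points $p,q$ are joined by a unique arc $[p,q]$, and this arc is a geodesic. If $Z$ is an $\R$-tree and $w\in Z$, each component of $Z\setminus\{w\}$ is open with boundary $\{w\}$, and $\rho(p,q)=\rho(p,w)+\rho(w,q)$ unless $p$ and $q$ lie in the same component. If there are at least three components, $w$ is a \emph{branch point}. Kirk \cite{Ki} proved that a metric space is a complete $\R$-tree if and only if it is injective and has unique geodesics.

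\subsection*{Minimizing extensions}

\begin{definition}
A Lipschitz map $u:X\to Z$ with $u=g$ on $Y$ is an \emph{AMLE} of $g$ if it satisfies \eqref{eq:amle}. It is an \emph{absolute minimizer} if
\[
\sup_U L(u,\cdot)\leq\sup_U L(h,\cdot)
\]
whenever $U\subseteq\Omega$ is open and $h:X\to Z$ is a Lipschitz map with $h=u$ on $X\setminus U$.
\end{definition}

The second notion is a metric form of Aronsson's variational problem; compare the strong AMLEs of Juutinen and Shanmugalingam \cite{JS}.

Suppose that $Z$ is injective, and put $K:=\Lip(u,\partial U)$. We can replace $u$ in $U$ by a $K$-Lipschitz extension of $u|_{\partial U}$. Hence \eqref{eq:amle} says that $\Lip(u,U)$ cannot be reduced by changing $u$ in $U$, which is the definition used in \cite{NS}. Moreover, an absolute minimizer satisfies $L(u,\cdot)\leq K$ in $U$. Splitting a path between two points of $\bar U$ at its first and last points outside $U$, and using \eqref{eq:path}, we get $\Lip(u,\bar U)\leq K$. Thus every absolute minimizer is an AMLE.

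\subsection*{Infinity harmonic maps}

A \emph{cone} with \emph{vertex} $x_0\in X$ and \emph{slope} $b\geq0$ is a function $\varphi=a+b\,d(\cdot,x_0)$, where $a\in\R$. For an open set $O\subseteq\Omega$, let $\Sub(O)$ be the class of functions $f:X\to\R$ such that
\[
f\leq\varphi\ \mbox{ on }\partial W\quad\mbox{implies}\quad f\leq\varphi\ \mbox{ in }W,
\]
for every open set $W\subseteq O$ and every cone $\varphi$ with vertex outside $W$. We do not require $W$ to be bounded or $f$ to be continuous, and we write $\Sub:=\Sub(\Omega)$. This is the comparison with cones from above of Crandall, Evans, and Gariepy \cite{CEG}, which characterizes infinity subharmonic functions in bounded Euclidean domains; see \cite{CDP} for length spaces.

\begin{definition}
A map $u:X\to Z$ is an \emph{infinity harmonic extension} of $g$ if $u=g$ on $Y$ and $\rho(z,u(\cdot))\in\Sub$ for every $z\in Z$.
\end{definition}

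\subsection*{Main results}

We begin with two theorems which rest on the finite difference inequality. The first holds for an arbitrary target.

\begin{thm}\label{thm:minimizing}
Every infinity harmonic extension $u$ of $g$ is an AMLE, and $\Lip(u,X)=\Lip(g,Y)$. If $g$ is bounded, then $u$ is bounded and is an absolute minimizer.
\end{thm}

The second extends Jensen's theorem to all $\R$-trees.

\begin{thm}\label{thm:comparison}
Assume that $Z$ is an $\R$-tree, and that $u$ and $v$ are infinity harmonic extensions of two bounded Lipschitz maps from $Y$ to $Z$. Then
\[
\sup_X\rho(u,v)=\sup_Y\rho(u,v).
\]
\end{thm}

Our existence theorem comes with a continuous dependence estimate.

\begin{thm}\label{thm:existence}
Assume that $Z$ is injective.
\begin{enumerate}
\item[(i)] If $g$ is bounded, or if $\dist(\cdot,Y)$ is bounded on $X$, then $g$ has an infinity harmonic extension.
\item[(ii)] If $v$ is an infinity harmonic extension of a Lipschitz map from $Y$ to $Z$, and $e:=\sup_Y\rho(g,v)<\infty$, then $g$ has an infinity harmonic extension $u$ with $\sup_X\rho(u,v)\leq e$.
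\end{enumerate}
\end{thm}

Theorems \ref{thm:minimizing} and \ref{thm:existence} together solve the existence problem for bounded data.

\begin{cor}\label{cor:existence}
Every bounded Lipschitz map from a nonempty closed subset of a length space into an injective metric space has an extension which is both an AMLE and an absolute minimizer.
\end{cor}

For trees we can say more.

\begin{thm}\label{thm:trees}
Assume that $Z$ is a complete $\R$-tree and $g$ is bounded. Then exactly one extension of $g$ is an absolute minimizer, and it is infinity harmonic. If the branch points of $Z$ have no accumulation point, then this extension is also the only AMLE of $g$.
\end{thm}

In particular, the theorem of Naor and Sheffield holds without local compactness. For finite trees the new assertion is existence, since the uniqueness argument of \cite{NS} does not depend on local compactness.

The first statement of Theorem \ref{thm:trees} holds for no other injective target. Indeed, by Kirk's theorem such a target contains two distinct geodesics with the same endpoints. Parametrized with constant speed, both are absolute minimizers for $X=[0,1]$ and $Y=\{0,1\}$. The second statement also needs a hypothesis on the tree, so the uniqueness part of the conjecture for $\R$-trees is false.

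\begin{thm}\label{thm:nonuniqueness}
There exist a compact length space $X$, a closed set $Y\subseteq X$, a compact $\R$-tree $Z$, and a Lipschitz map $g:Y\to Z$ which has two distinct AMLEs.
\end{thm}

Real-valued AMLEs exist for unbounded data as well \cite{Mi,Ju}. Our last result shows that this fails as soon as a third ray is attached to the line.

\begin{thm}\label{thm:nonexistence}
Let $Z$ be the union of three infinite rays with a common endpoint. There exist a countable metric graph $X$, a closed set $Y\subseteq X$, and a Lipschitz map $g:Y\to Z$ which has no AMLE.
\end{thm}

\subsection*{Overview of this article}

In Section \ref{sec:three} we derive the finite difference inequality and prove Theorems \ref{thm:minimizing} and \ref{thm:comparison}. Section \ref{sec:four} contains the proof of Theorem \ref{thm:existence}. In Section \ref{sec:five} we pass from minimality back to comparison with cones, and obtain Theorem \ref{thm:trees}. The two counterexamples are constructed in Section \ref{sec:six}, and Section \ref{sec:seven} lists some remaining questions.

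\section{The finite difference inequality}\label{sec:three}

We first record the elementary properties of cones that we need.

\begin{lem}\label{lem:cones}
Let $W\subseteq\Omega$ be open, and let $\varphi$ be a cone of slope $b$ with vertex outside $W$.
\begin{enumerate}
\item[(i)] If $w:X\to\R$ is Lipschitz, $L(w,\cdot)\leq b$ in $W$, and $w\leq\varphi$ on $\partial W$, then $w\leq\varphi$ in $W$.
\item[(ii)] If $\psi$ is a cone with vertex outside $W$ and $\varphi+\psi\geq0$ on $\partial W$, then $\varphi+\psi\geq0$ in $W$. In particular, if $\varphi\geq0$ on $\partial W$, then $\varphi\geq0$ in $W$.
\item[(iii)] The class $\Sub$ contains the constants and the negatives of cones with vertex in $Y$. It is closed under adding constants and under finite-valued suprema of arbitrary families.
\item[(iv)] If $f\in\Sub$ and $-\varphi\leq f$ on $\partial W$, then the function $\tilde f$ which equals $\max\{f,-\varphi\}$ in $W$ and $f$ elsewhere belongs to $\Sub$.
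\end{enumerate}
\end{lem}

\begin{proof}
Let $x_0$ be the vertex of $\varphi$. Given $x\in W$ and $\eta>0$, follow a path from $x$ to $x_0$ of length at most $d(x,x_0)+\eta$. It first leaves $W$ at a point $y\in\partial W$, after length $\ell$, and $d(y,x_0)+\ell\leq d(x,x_0)+\eta$. Under the hypotheses of (i),
\[
w(x)\leq w(y)+b\ell\leq\varphi(y)+b\ell\leq\varphi(x)+b\eta,
\]
which proves (i). In (ii) we may assume by symmetry that $\varphi$ has the larger slope, and apply (i) to $w=-\psi$. Statement (iii) follows from (ii) and the definition of $\Sub$.

For (iv), let $V\subseteq\Omega$ be open and let $\psi$ be a cone with vertex outside $V$ such that $\tilde f\leq\psi$ on $\partial V$. Since $f\leq\tilde f$ and $f\in\Sub$, we have $f\leq\psi$ on $\bar V$. A point of $\partial(V\cap W)$ lies either in $\bar V\cap\partial W$, where $-\varphi\leq f\leq\psi$, or in $W\cap\partial V$, where $-\varphi\leq\tilde f\leq\psi$. By (ii), $-\varphi\leq\psi$ in $V\cap W$. Thus $\tilde f\leq\psi$ in $V$.
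\end{proof}

For a Lipschitz function $f:X\to\R$ and $\ep>0$, define
\[
f^\ep(x):=\sup_{B(x,\ep)}f\quad\mbox{and}\quad S_\ep f(x):=\frac{f^\ep(x)-f(x)}{\ep}.
\]
The next lemma is the observation of \cite{AS1,AS2}, written for length spaces. Inequality \eqref{eq:fd} says that $f^\ep$ is a subsolution of the finite difference infinity Laplace equation.

\begin{lem}\label{lem:balls}
Let $f\in\Sub(O)$ be Lipschitz. If $B(x,r)\subseteq O$, then
\begin{equation}\label{eq:cone-estimate}
f\leq f(x)+S_rf(x)\,d(x,\cdot)\ \mbox{ in }B(x,r),\quad\mbox{and}\quad L(f,x)\leq S_rf(x).
\end{equation}
If $B(x,2\ep)\subseteq O$, then
\begin{equation}\label{eq:fd}
\sup_{B(x,\ep)}f^\ep-f^\ep(x)\geq\ep S_\ep f(x)\geq f^\ep(x)-\inf_{B(x,\ep)}f^\ep,
\end{equation}
and for each $\kappa>0$ there is a point $x'\in B(x,\ep)$ such that
\begin{equation}\label{eq:step}
f^\ep(x')\geq f^\ep(x)+\ep\left(S_\ep f(x)-\kappa\right)\quad\mbox{and}\quad S_\ep f(x')\geq S_\ep f(x)-\kappa.
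\end{equation}
\end{lem}

\begin{proof}
The first inequality in \eqref{eq:cone-estimate} holds on the boundary of $B(x,r)\setminus\{x\}$, and hence inside. If $y,y'\in B(x,\eta)$ with $\eta<r/3$, we may apply it in $B(y,r-\eta)$ to get
\[
f(y')-f(y)\leq\frac{f^r(x)-f(y)}{r-\eta}\,d(y,y').
\]
Sending $\eta\to0$ gives the second inequality.

Taking $r=2\ep$ in \eqref{eq:cone-estimate}, we find that $2f^\ep(x)\leq f(x)+f^{2\ep}(x)$. Since $X$ is a length space, $\sup_{B(x,\ep)}f^\ep=f^{2\ep}(x)$. Also $f^\ep\geq f(x)$ in $B(x,\ep)$. This proves \eqref{eq:fd}. Now choose $x'\in B(x,\ep)$ at which $f^\ep$ is within $\ep\kappa$ of its supremum over this ball. The first inequality in \eqref{eq:step} follows from \eqref{eq:fd}, and the second follows from the first because $f(x')\leq f^\ep(x)$.
\end{proof}

Iterating \eqref{eq:step} produces steep paths which run all the way to the boundary.

\begin{lem}\label{lem:march}
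Let $f\in\Sub$ be bounded and Lipschitz, and let $U\subseteq\Omega$ be open. If $x\in U$ and $L(f,x)>\beta\geq0$, then there is a path from $x$ to a point $y\in\partial U$, contained in $U$ except for its last point, whose length $\ell$ satisfies $f(y)-f(x)>\beta\ell$.
\end{lem}

\begin{proof}
Put $K:=\Lip(f,X)$ and $D:=\dist(x,X\setminus U)>0$. Fix $\beta'\in(\beta,L(f,x))$, and choose $0<\ep<D/2$ so small that
\[
(2\beta'+3K)\ep<(\beta'-\beta)D.
\]
Set $x_0:=x$, so that $S_\ep f(x_0)\geq L(f,x)$. As long as $B(x_k,2\ep)\subseteq U$, choose $x_{k+1}$ according to \eqref{eq:step}, with $\kappa=2^{-k-1}(L(f,x)-\beta')$. The sum of these errors is at most $L(f,x)-\beta'$, so
\[
f^\ep(x_{k+1})\geq f^\ep(x_k)+\ep\beta'.
\]
Since $f$ is bounded, the process stops at some $x_N\in U$ with $B(x_N,2\ep)\not\subseteq U$. Join consecutive points by paths of length less than $\ep$, which lie in $U$. Then join $x_N$ to $X\setminus U$ by a path of length less than $2\ep$, stopped at its first point $y\notin U$. The total length satisfies $D\leq\ell\leq(N+2)\ep$, and therefore
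\[
f(y)\geq f^\ep(x_N)-3K\ep\geq f(x)+\beta'\ell-(2\beta'+3K)\ep>f(x)+\beta\ell.\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:minimizing}}]
The first assertion is the usual argument with cones; compare \cite{CEG,NS}. Let $U\subseteq\Omega$ be open, and suppose that $\partial U\subseteq E\subseteq X\setminus U$ and $K:=\Lip(u,E)<\infty$. For $y\in E$, the inequality $\rho(u(y),u(\cdot))\leq Kd(y,\cdot)$ holds on $\partial U$ and hence in $U$. Consequently, for $x\in U$, the inequality $\rho(u(x),u(\cdot))\leq Kd(x,\cdot)$ holds on the boundary of $U\setminus\{x\}$ and hence in $U$. Thus $\Lip(u,U\cup E)=K$. Taking $(U,E)=(\Omega,Y)$ gives $\Lip(u,X)=\Lip(g,Y)$, and taking $E=\partial U$ gives \eqref{eq:amle}.

Now let $g$ be bounded. Comparison with constants in $\Omega$ shows that $u$ is bounded. Suppose that $h$ is Lipschitz, $h=u$ outside an open set $U\subseteq\Omega$, and
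\[
\beta:=\sup_UL(h,\cdot)<\sup_UL(u,\cdot).
\]
Call a path $\gamma:[0,\ell]\to X$, parametrized by arclength, \emph{steep} if $\gamma((0,\ell))\subseteq U$ and $\rho(u(\gamma(0)),u(\gamma(\ell)))>\beta\ell$. Near a point of $U$ at which $L(u,\cdot)>\beta$, there is a steep path contained in $U$.

We claim that if $\gamma$ is steep and ends in $U$, then there is a steep path from $\gamma(0)$ to $\partial U$. Let $f:=\rho(u(\gamma(0)),u(\cdot))\in\Sub$, and choose $\beta'>\beta$ with $f(\gamma(\ell))>\beta'\ell$. The function $t\mapsto f(\gamma(t))-\beta't$ has a positive maximum at some $t_0\in(0,\ell]$. For $t<t_0$ we have $f(\gamma(t_0))-f(\gamma(t))\geq\beta'(t_0-t)$, and so $L(f,\gamma(t_0))\geq\beta'$. Follow $\gamma$ up to time $t_0$, and continue along the path from $\gamma(t_0)$ given by Lemma \ref{lem:march}. The resulting path is steep, which proves the claim.

Apply the claim, reverse the path, and apply it again. We obtain a steep path with both endpoints on $\partial U$. Since $u=h$ at these endpoints, this contradicts \eqref{eq:path} for $h$.
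\end{proof}

The proof of the comparison theorem descends from Le Gruyer's argument on finite graphs \cite{LG} and its adaptations in \cite{AS1,NS}. Since suprema need not be attained, we work with points which almost maximize the product of a discrete slope and the excess distance between $u$ and $v$. At such a point the slopes of $u$ and $v$ are almost equal, so we can take a step following either map. One of the two steps leads away from a fixed point of the tree.

\begin{proof}[{\bf Proof of Theorem \ref{thm:comparison}}]
By Theorem \ref{thm:minimizing}, $u$ and $v$ are bounded and have a common Lipschitz constant $K>0$. Suppose that $m:=\sup_Y\rho(u,v)<c<\sup_X\rho(u,v)$. Fix $\ep>0$ with $10K\ep<c-m$, and fix $z_0\in Z$. With $y$ and $y'$ ranging over $B(x,\ep)$, define
\begin{align*}
H(x)&:=\sup_{y,y'}\rho(u(y),v(y')),\\
\alpha(x)&:=\sup_y\rho(u(y),v(x))-\rho(u(x),v(x)),\\
\beta(x)&:=\sup_y\rho(u(x),v(y))-\rho(u(x),v(x)),\\
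Q(x)&:=\sup_y\max\{\rho(z_0,u(y)),\rho(z_0,v(y))\},
\end{align*}
and $s:=\max\{\alpha,\beta\}$. These functions are nonnegative and bounded above by some constant $R$. The set $E:=\{H>c\}$ contains the nonempty open set $\{\rho(u,v)>c\}$.

\emph{Step 1: the two moves.} Let $x\in E$. Then $\rho(u(x),v(x))>m+8K\ep$, and in particular $B(x,2\ep)\subseteq\Omega$. By the intermediate value theorem, there is a point $w\in[u(x),v(x)]$ such that the functions $a:=\rho(w,u)$ and $b:=\rho(w,v)$ satisfy
\begin{equation}\label{eq:center}
a^\ep(x)=b^\ep(x).
\end{equation}
Since $|a(x)-b(x)|\leq K\ep$ and $a(x)+b(x)>8K\ep$, both $a(x)$ and $b(x)$ exceed $2K\ep$. Hence $u$ and $v$ map $B(x,2\ep)$ into two different components $C_u$ and $C_v$ of $Z\setminus\{w\}$, and
\begin{equation}\label{eq:split}
\rho(u(y),v(y'))=a(y)+b(y')\quad\mbox{for all }y,y'\in B(x,2\ep).
\end{equation}
It follows that $H=a^\ep+b^\ep$, $\alpha=\ep S_\ep a$, and $\beta=\ep S_\ep b$ in $B(x,\ep)$.

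Given $\kappa>0$, Lemma \ref{lem:balls} provides $x_u\in B(x,\ep)$ with $a^\ep(x_u)\geq a^\ep(x)+\alpha(x)-\kappa$ and $\alpha(x_u)\geq\alpha(x)-\kappa$. Since $b^\ep(x_u)\geq b(x)=b^\ep(x)-\beta(x)$, we have
\begin{equation}\label{eq:move}
H(x_u)\geq H(x)+\alpha(x)-\beta(x)-\kappa\quad\mbox{and}\quad s(x_u)\geq\alpha(x)-\kappa.
\end{equation}
By \eqref{eq:center}, $Q(x)\leq\rho(z_0,w)+a^\ep(x)$. If $z_0\notin C_u$, then $\rho(z_0,u)=\rho(z_0,w)+a$ in $B(x,2\ep)$, and therefore
\begin{equation}\label{eq:progress}
Q(x_u)\geq\rho(z_0,w)+a^\ep(x_u)\geq Q(x)+\alpha(x)-\kappa.
\end{equation}
Exchanging $u$ and $v$, we obtain a point $x_v$ with the corresponding properties. As $z_0$ lies in at most one of $C_u$ and $C_v$, either \eqref{eq:progress} or its analogue for $x_v$ holds.

\emph{Step 2: the slope does not vanish identically in $E$.} Otherwise, \eqref{eq:split} shows that $\rho(u,v)\leq\rho(u(x),v(x))$ in $B(x,\ep)$ for every $x\in E$. Then $\rho(u,v)$ is locally constant on $\{\rho(u,v)>c\}$. One of its level sets is therefore nonempty, open, closed, and disjoint from $Y$. This is impossible because $X$ is connected.

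\emph{Step 3: iteration.} Set $F:=(H-c)s$. By Step 2, $M:=\sup_EF$ is positive and finite. Put
\[
\mu:=\frac{M}{2R},\qquad\tau_0:=\min\left\{\frac M2,\frac{\mu}{2(1+1/\mu)}\right\},\qquad C:=1+2R(1+1/\mu).
\]
Suppose that $x\in E$ and $F(x)\geq M-\tau$, where $0<\tau\leq\tau_0$. Then $H(x)-c\geq\mu$ and $s(x)\geq\mu$. Let $\delta:=|\alpha(x)-\beta(x)|$. Move to $x_u$ if $\alpha(x)\geq\beta(x)$, and to $x_v$ otherwise. For small $\kappa$ the new point belongs to $E$, and sending $\kappa\to0$ in \eqref{eq:move} gives
\[
M\geq(H(x)-c+\delta)s(x)\geq M-\tau+\delta\mu.
\]
Thus $\theta:=\delta+\tau\leq(1+1/\mu)\tau\leq\mu/2$.

Next take $\kappa=\tau$, and let $x'$ be one of $x_u,x_v$ for which the estimate \eqref{eq:progress} is available. Then
\[
H(x')\geq H(x)-\theta,\qquad s(x')\geq s(x)-\theta,\qquad Q(x')\geq Q(x)+s(x)-\theta.
\]
Hence $x'\in E$, and
\[
F(x')\geq F(x)-2R\theta\geq M-C\tau,\qquad Q(x')\geq Q(x)+\mu/2.
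\]
Choose an integer $N>2R/\mu$ and a point of $E$ at which $F\geq M-C^{-N}\tau_0$. Starting there, we can repeat this move $N$ times. We arrive at a point where $Q>R$, a contradiction.
\end{proof}

\section{Existence}\label{sec:four}

In this section $Z$ is injective. For $a:Z\to\R$, we use the conjugate function
\[
a^*(z):=\sup_{z'\in Z}\left(\rho(z,z')-a(z')\right),
\]
which is familiar from the theory of injective hulls \cite{Is,Dr}. Conjugation reverses order, and
\[
\big(\inf_ia_i\big)^*=\sup_ia_i^*,\qquad(a+c)^*=a^*-c,\qquad\rho(p,\cdot)^*=\rho(p,\cdot).
\]
A function $a$ is admissible exactly when $a^*\leq a$. In that case $a^*$ is real-valued,
\begin{equation}\label{eq:double}
a^*\leq a^{**}\leq a,\quad\mbox{and}\quad a^{***}=a^*.
\end{equation}
Indeed, $a^{**}\leq a$ is immediate from the definition, and conjugating $a^*\leq a$ gives $a^*\leq a^{**}$. Conjugating $a^{**}\leq a$ gives $a^*\leq a^{***}$, while $(a^*)^{**}\leq a^*$ by definition.

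If $a$ is admissible and $p$ satisfies $\rho(p,\cdot)\leq a$, then $a^*\leq\rho(p,\cdot)\leq a$. In particular,
\begin{equation}\label{eq:point}
a^*=a\quad\mbox{implies that}\quad a=\rho(p,\cdot)\ \mbox{ for some }p\in Z.
\end{equation}

Let $\mathcal A$ be the set of functions $A:X\times Z\to\R$ such that $A(x,\cdot)$ is admissible for every $x$, and $A^*(\cdot,z)\in\Sub$ for every $z$. Here the conjugate is taken in the second variable. We think of $A(x,z)$ as an upper bound for $\rho(u(x),z)$, and of $A^*(x,z)$ as the lower bound which it implies. Requiring the lower bounds to be subsolutions makes $\mathcal A$ closed under decreasing limits, without any compactness.

\begin{prop}\label{prop:perron}
Suppose that $A_0\in\mathcal A$ and $\sup_{X\times Z}(A_0-A_0^*)<\infty$. Then there is a map $u:X\to Z$ such that, for every $z\in Z$,
\[
\rho(u(\cdot),z)\in\Sub\quad\mbox{and}\quad\rho(u(\cdot),z)\leq A_0(\cdot,z).
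\]
\end{prop}

\begin{proof}
The pointwise infimum of a totally ordered family of admissible functions is admissible. Its conjugate is the supremum of the conjugates. By Lemma \ref{lem:cones}(iii), every nonempty chain in $\mathcal A$ therefore has a lower bound in $\mathcal A$. By Zorn's lemma, $\mathcal A$ has a minimal element $A\leq A_0$. According to \eqref{eq:double}, $A^{**}\in\mathcal A$ and $A^{**}\leq A$, so that
\begin{equation}\label{eq:reflexive}
A^{**}=A.
\end{equation}

\emph{Step 1: $A(\cdot,z)\in\Sub$ for every $z$.} Let $W\subseteq\Omega$ be open, and let $\varphi$ be a cone with vertex outside $W$ such that $A(\cdot,z)\leq\varphi$ on $\partial W$. Since $0\leq A(\cdot,z)$ and $A^*(\cdot,z)\leq A(\cdot,z)$, and since both $0$ and $A^*(\cdot,z)$ belong to $\Sub$, we have
\begin{equation}\label{eq:room}
\varphi\geq0\quad\mbox{and}\quad\varphi\geq A^*(\cdot,z)\quad\mbox{in }W.
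\end{equation}
Define $\tilde A(x,z):=\min\{A(x,z),\varphi(x)\}$ for $x\in W$ and this particular $z$, and let $\tilde A:=A$ at all other points of $X\times Z$. By \eqref{eq:room}, each $\tilde A(x,\cdot)$ is admissible. For every $z'\in Z$,
\[
\tilde A^*(x,z')=\begin{cases}\max\{A^*(x,z'),\ \rho(z,z')-\varphi(x)\}&\mbox{if }x\in W,\\ A^*(x,z')&\mbox{otherwise}.\end{cases}
\]
On $\partial W$ we have $\rho(z,z')-\varphi\leq\rho(z,z')-A(\cdot,z)\leq A^*(\cdot,z')$. Lemma \ref{lem:cones}(iv), applied to the cone $\varphi-\rho(z,z')$, shows that $\tilde A^*(\cdot,z')\in\Sub$. Thus $\tilde A\in\mathcal A$. By minimality $\tilde A=A$, which means that $A(\cdot,z)\leq\varphi$ in $W$.

\emph{Step 2: $A=A^*$.} The number $e:=\sup_{X\times Z}(A-A^*)$ is finite, because $A_0^*\leq A^*\leq A\leq A_0$. Set
\[
\hat A:=\min\{A,\ A^*+e/2\}.
\]
By \eqref{eq:reflexive},
\[
\hat A^*=\max\{A^*,\ A-e/2\}.
\]
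Each entry of this maximum is at most each entry of the minimum defining $\hat A$, so $\hat A(x,\cdot)$ is admissible. By Step 1 and Lemma \ref{lem:cones}(iii), $\hat A^*(\cdot,z)\in\Sub$. Thus $\hat A\in\mathcal A$, and minimality gives $A\leq A^*+e/2$. Hence $e\leq e/2$, and $e=0$.

By \eqref{eq:point}, for every $x$ there is a point $u(x)$ with $A(x,\cdot)=\rho(u(x),\cdot)$. This is the required map.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:existence}}]
For $K\geq\Lip(g,Y)$, define
\[
A_0(x,z):=\inf_{y\in Y}\left(\rho(g(y),z)+Kd(x,y)\right).
\]
Each $A_0(x,\cdot)$ is admissible by the triangle inequality, and
\[
A_0^*(x,z)=\sup_{y\in Y}\left(\rho(g(y),z)-Kd(x,y)\right).
\]
Thus $A_0\in\mathcal A$ by Lemma \ref{lem:cones}(iii), and $A_0-A_0^*\leq2K\dist(x,Y)$. If $\dist(\cdot,Y)$ is bounded, Proposition \ref{prop:perron} applies. The resulting map equals $g$ on $Y$, since $A_0(y,g(y))=0$ for $y\in Y$.

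In the setting of (ii), take $K\geq\Lip(v,X)$ as well, and define
\[
A_1(x,z):=\min\{A_0(x,z),\ \rho(v(x),z)+e\}.
\]
Since $\rho(g(y),v(x))\leq e+Kd(x,y)$ for $y\in Y$, each $A_1(x,\cdot)$ is admissible. Moreover,
\[
A_1^*(x,z)=\max\{A_0^*(x,z),\ \rho(v(x),z)-e\}.
\]
Hence $A_1\in\mathcal A$ and $A_1-A_1^*\leq2e$. Proposition \ref{prop:perron} gives an infinity harmonic extension $u$ of $g$ with $\rho(u(x),v(x))\leq A_1(x,v(x))\leq e$. This proves (ii). The case of bounded $g$ in (i) follows by taking $v$ to be constant.
\end{proof}

\section{Applications to tree-valued extensions}\label{sec:five}

In this section $Z$ is a complete $\R$-tree and $g$ is bounded. By Theorems \ref{thm:minimizing}, \ref{thm:comparison}, and \ref{thm:existence}, $g$ has exactly one infinity harmonic extension, and it is an absolute minimizer. To prove Theorem \ref{thm:trees}, we must show that minimizing extensions are infinity harmonic.

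\begin{prop}\label{prop:strong}
Every absolute minimizer $u$ is infinity harmonic.
\end{prop}

\begin{proof}
Fix $z\in Z$ and set $f:=\rho(z,u)$. Let $W\subseteq\Omega$ be open, and let $\varphi$ be a cone of slope $b$, with vertex outside $W$, such that $f\leq\varphi$ on $\partial W$. Then $\varphi\geq0$ in $W$. The set $V:=\{x\in W:f(x)>\varphi(x)\}$ is open, and $f=\varphi$ on $\partial V$.

For $x\in\bar V$, let $h(x)$ be the point of $[z,u(x)]$ at distance $\varphi(x)$ from $z$. Set $h:=u$ outside $V$; the two definitions agree on $\partial V$. For $x,y\in\bar V$, either $h(x)$ and $h(y)$ lie on a common geodesic from $z$, or both lie on $[u(x),u(y)]$. Therefore
\[
\rho(h(x),h(y))\leq\max\{|\varphi(x)-\varphi(y)|,\ \rho(u(x),u(y))\},
\]
and $h$ is Lipschitz. If $x\in V$ and $y$ is close to $x$, then $\rho(u(x),u(y))<f(x)-\varphi(y)$, which implies that $h(y)\in[z,u(x)]$. Thus $L(h,\cdot)\leq b$ in $V$. Since $u$ is an absolute minimizer, $L(f,\cdot)\leq L(u,\cdot)\leq b$ in $V$. By Lemma \ref{lem:cones}(i), $V$ is empty.
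\end{proof}

Condition \eqref{eq:amle} is harder to use, because two points of $\partial U$ may be mapped into different branches. For finite trees, its equivalence with comparison with cones was established in \cite{NS}. We first work near a single branch point.

\begin{lem}\label{lem:ascent}
Assume that the branch points of $Z$ have no accumulation point. Let $u$ be an AMLE, $z\in Z$, and $f:=\rho(z,u)$. Suppose that $x\in\Omega$ and $L(u,x)>0$. Then for every sufficiently small $r>0$ and every $\kappa>0$, there is a point $y\in B(x,r)$ such that
\[
f(y)\geq f(x)+rL(u,x)-\kappa\quad\mbox{and}\quad L(u,y)\geq L(u,x)-\kappa.
\]
\end{lem}

\begin{proof}
Put $p:=u(x)$, $F:=f-f(x)$, and $h:=\max\{F,0\}$. Choose an open ball in $Z$ centered at $p$ which contains no branch point other than $p$, and which does not contain $z$ unless $z=p$. This ball is a union of intervals, or \emph{legs}, issuing from $p$. Call a leg \emph{outgoing} if it does not point toward $z$. Choose $O:=B(x,r_0)\subseteq\Omega$ so that $u(\bar O)$ lies in the ball. For $y\in\bar O$, we have $F(y)=\rho(p,u(y))$ if $u(y)$ lies on an outgoing leg, and $F(y)=-\rho(p,u(y))$ otherwise. Consequently, for $y,y'\in\bar O$,
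\begin{equation}\label{eq:star}
\rho(u(y),u(y'))=\begin{cases}h(y)+h(y')&\mbox{if $u(y),u(y')$ lie on distinct outgoing legs},\\ |F(y)-F(y')|&\mbox{otherwise}.\end{cases}
\end{equation}

\emph{Step 1: $h\in\Sub(O)$.} Let $W\subseteq O$ be open, and let $\varphi$ be a cone of slope $b$, with vertex outside $W$, such that $h\leq\varphi$ on $\partial W$. Then $\varphi\geq0$ in $W$. Fix an outgoing leg, and let $U$ be the open set of points of $W$ at which $h>\varphi$ and $u$ lies on this leg. On $\partial U$ we have $h=\varphi$, and $u$ takes values in the closure of the leg. Hence $\Lip(u,\partial U)\leq b$. By \eqref{eq:amle}, $L(h,\cdot)\leq b$ in $U$, and so $U$ is empty by Lemma \ref{lem:cones}(i). As this holds for each outgoing leg, $h\leq\varphi$ in $W$.

Now fix $r<r_0$ and set $\sigma:=S_rh(x)$. By \eqref{eq:cone-estimate},
\begin{equation}\label{eq:h-bound}
h\leq\sigma d(x,\cdot)\ \mbox{ in }B(x,r),\quad\mbox{and}\quad L(h,x)\leq\sigma.
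\end{equation}

\emph{Step 2: $L(u,x)\leq\sigma$.} Let $b>\sigma$, and choose $0<r_1<r/4$ so that $h$ is $b$-Lipschitz in $B(x,4r_1)$. Suppose that $y,y'\in B(x,2r_1)$ are mapped to distinct outgoing legs. An almost shortest path between them stays in $B(x,4r_1)$ and passes through a point where $u=p$ and $h=0$. Thus $h(y)+h(y')\leq b\,d(y,y')$. By \eqref{eq:star},
\begin{equation}\label{eq:collapse}
\rho(u(y),u(y'))\leq\max\{|F(y)-F(y')|,\ b\,d(y,y')\}\quad\mbox{for all }y,y'\in B(x,2r_1).
\end{equation}
If $y\in B(x,r_1)$ is close enough to $x$, then $\sigma(r_1+d(x,y))\leq F(y)+br_1$. For such $y$, put $W:=B(y,r_1)\setminus\{y\}$ and $\varphi:=F(y)+b\,d(y,\cdot)$. By \eqref{eq:h-bound}, $F\leq\varphi$ on $\partial W$. On the boundary of $U:=W\cap\{F>\varphi\}$ we have $F=\varphi$, so $\Lip(u,\partial U)\leq b$ by \eqref{eq:collapse}. As in Step 1, $U$ is empty. It follows that $F$ is $b$-Lipschitz near $x$, and then \eqref{eq:collapse} gives $L(u,x)\leq b$.

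\emph{Step 3: the choice of $y$.} Let $0<\theta<r$ and $0<\eta<\sigma\theta$. Choose $y_1\in B(x,r)$ with $h(y_1)\geq\sigma r-\eta$, and a path from $x$ to $y_1$ of length less than $r$. By \eqref{eq:h-bound}, its length exceeds $r-\theta$, and $h\leq\sigma(r-\theta)$ at arclength $r-\theta$. The remaining part of the path has length less than $\theta$, and along it $h$ increases by at least $\sigma\theta-\eta$. By \eqref{eq:path}, this part contains a point $y$ with $L(u,y)\geq\sigma-\eta/\theta$. Also
\[
h(y)\geq\sigma r-\eta-\theta\Lip(u,X).
\]
Taking first $\theta$ and then $\eta$ small, we have $h(y)>0$, and so $F(y)=h(y)$. The lemma now follows from Step 2.
\end{proof}

We use Ekeland's principle \cite{Ek} in the following form. If $\Phi$ is upper semicontinuous and bounded on a complete metric space $E$, $x_1\in E$, and $\lambda>0$, then there is a point $x\in E$ such that $\Phi(x)\geq\Phi(x_1)$ and $\Phi\leq\Phi(x)+\lambda d(x,\cdot)$ on $E$.

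\begin{prop}\label{prop:weak}
Assume that $X$ is complete and that the branch points of $Z$ have no accumulation point. Then every AMLE $u$ of $g$ is infinity harmonic.
\end{prop}

\begin{proof}
Fix $z\in Z$ and set $f:=\rho(z,u)$. We first check that $f\leq R:=\sup_Y\rho(z,g)$. If $f(x)>R$, let $q\in[z,u(x)]$ be at distance $R$ from $z$, and let $C$ be the component of $Z\setminus\{q\}$ containing $u(x)$. Then $U:=u^{-1}(C)$ is an open subset of $\Omega$, and $u=q$ on $\partial U$. By \eqref{eq:amle}, $u=q$ in $U$, which is absurd.

Suppose that $f\notin\Sub$. Then there are an open set $W\subseteq\Omega$, a cone $\varphi$ of slope $b$ with vertex outside $W$, and a constant $c>0$, such that $f\leq\varphi$ on $\partial W$ and $V:=\{x\in W:f(x)-\varphi(x)>c\}$ is nonempty. Note that $\varphi\geq0$ in $W$. By Lemma \ref{lem:cones}(i), there is a point $x_1\in V$ with $L(u,x_1)>b$. Put $\lambda:=(L(u,x_1)-b)/3$ and $\Lambda:=R/\lambda$.

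The set $E:=\{x\in W:f(x)-\varphi(x)\geq c\}$ is closed in $X$, and $c\leq f-\varphi\leq R$ on $E$. Apply Ekeland's principle on $E$ to
\[
\Phi:=f-\varphi+\Lambda L(u,\cdot).
\]
The resulting point $x$ satisfies $\Phi(x)\geq\Phi(x_1)$, and hence $L(u,x)\geq L(u,x_1)-\lambda=b+2\lambda$. Take $r$ small, with $B(x,r)\subseteq W$, and take $0<\kappa<\lambda r/(1+\Lambda)$. The point $y\in B(x,r)$ given by Lemma \ref{lem:ascent} satisfies
\[
(f-\varphi)(y)\geq(f-\varphi)(x)+2\lambda r-\kappa.
\]
Thus $y\in E$ and $\Phi(y)\geq\Phi(x)+2\lambda r-(1+\Lambda)\kappa>\Phi(x)+\lambda d(x,y)$. This contradicts the choice of $x$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:trees}}]
The first statement follows from Proposition \ref{prop:strong} and the remarks preceding it. If $X$ is complete, the second follows in the same way from Proposition \ref{prop:weak}.

In general, the completion $\hat X$ is a length space, and an AMLE $u$ of $g$ extends continuously to $\hat X$. Let $U\subseteq\hat X$ be open and disjoint from the closure of $Y$. The set $U\cap X$ is dense in $U$, and its boundary $\partial_X(U\cap X)$ in $X$ is contained in $\partial U$. Hence
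\[
\Lip(u,\bar U)=\Lip(u,U\cap X)=\Lip(u,\partial_X(U\cap X))\leq\Lip(u,\partial U).
\]
Thus the extended map is an AMLE on $\hat X$, and it is uniquely determined by $g$.
\end{proof}

\section{Nonuniqueness and nonexistence}\label{sec:six}

In the first example, the tree branches so often that the boundary of every open set contains two points at which the maximal Lipschitz constant is attained.

\begin{proof}[{\bf Proof of Theorem \ref{thm:nonuniqueness}}]
Take the infinite tree in which each vertex has degree three, and fix a vertex $o$. Give length $2^{-k}$ to the edges which join vertices $k-1$ and $k$ steps from $o$. The completion $Z$ is a compact $\R$-tree with $\rho(o,\cdot)\leq1$. For every $q\in Z$, each component of $Z\setminus\{q\}$ contains a vertex. Let
\[
X:=Z\times[0,1],\qquad d((p,t),(p',t')):=\rho(p,p')+|t-t'|,\qquad Y:=Z\times\{1\}.
\]
Define $u(p,t):=p$ and $g:=u|_Y$.

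The map $u$ is not infinity harmonic. Indeed, let $x_0:=(o,0)$. The inequality $\rho(o,u)\leq\frac12d(\cdot,x_0)$ holds on $Y\cup\{x_0\}$, which is the boundary of $\Omega\setminus\{x_0\}$. It fails at $(p,0)$ for each $p\neq o$. In view of Theorems \ref{thm:minimizing} and \ref{thm:existence}, it remains to show that $u$ is an AMLE.

Since $u$ is $1$-Lipschitz and is an isometry on each slice $Z\times\{t\}$, it suffices to show that if $U\subseteq\Omega$ is open and nonempty, then some slice contains two points of $\partial U$. Suppose that every slice contains at most one. We say that a point of $X\setminus\partial U$ has type \emph{in} if it belongs to $U$, and type \emph{out} otherwise. The type is locally constant on $X\setminus\partial U$. A slice which meets $U$ either lies in $U$, or contains a single point of $\partial U$ and a component of its complement lies in $U$. In both cases, there are a vertex $c$ and a time $t_0$ with $(c,t_0)\in U$.

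We assign a type to each $t\in[0,1]$. If $(c,t)\notin\partial U$, it is the type of $(c,t)$. If $(c,t)\in\partial U$, each of the three components of $(Z\setminus\{c\})\times\{t\}$ has a type, and we choose the one which occurs at least twice.

We claim that the type of $t$ is locally constant. This is clear when $(c,t)\notin\partial U$. Otherwise, choose $p_1$ and $p_2$ in different components of $Z\setminus\{c\}$ so that both $(p_i,t)$ have the type of $t$. For $t'$ near $t$, both $(p_i,t')$ still have this type. If $(c,t')\in\partial U$, then $t'$ has this type by definition. If not, at least one of the arcs $[p_i,c]\times\{t'\}$ misses $\partial U$, and we reach the same conclusion.

Thus all $t\in[0,1]$ have the same type. But $t_0$ has type in, while $1$ has type out because $U\cap Y$ is empty. This is a contradiction.
\end{proof}

The second example is modeled on Yablo's paradox \cite{Ya}. We arrange three sequences of vertices in a cycle, so that the behavior of each sequence at infinity must be the opposite of that of the next.

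\begin{proof}[{\bf Proof of Theorem \ref{thm:nonexistence}}]
Label the rays by residues modulo $3$, and let $o$ be their common endpoint. We write $\langle k,h\rangle$ for the point at height $h$ on the ray with label $k$ modulo $3$. For $k\geq1$, set
\[
\delta_k:=4^{-k},\qquad\sigma_k:=1-\delta_k,\qquad\tau_k:=1-\tfrac12\delta_k,\qquad\ell_k:=\frac{k}{2\delta_k}.
\]
Note that $\sigma_k<\tau_k<\sigma_{k+1}$. The graph $X$ has vertices $p_k,y_k^+,y_k^-$ for $k\geq1$, and the following edges:
\begin{itemize}
\item an edge of length $\ell_k$ from $p_k$ to $y_k^+$;
\item an edge of length $k/\sigma_k$ from $p_k$ to $y_k^-$;
\item an edge of length $(k+j)/\tau_k$ from $p_k$ to $p_j$, whenever $j>k$ and $j\equiv k+1\pmod3$.
\end{itemize}
The graph is connected, and all edges have length at least $1$. We give it the path metric. Let $Y:=\{y_k^\pm:k\geq1\}$, and define
\[
g(y_k^+):=\langle k,\,k+\sigma_k\ell_k\rangle,\qquad g(y_k^-):=o.
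\]
Sending $p_k$ to $\langle k,k\rangle$, and each edge to a geodesic of constant speed, we obtain a $1$-Lipschitz extension of $g$. In particular, $\Lip(g,Y)\leq1$.

Suppose that $u$ is an AMLE of $g$. Taking $U=\Omega$ in \eqref{eq:amle}, we see that $u$ is $1$-Lipschitz. The edges to $y_k^\pm$ then force
\[
u(p_k)=\langle k,\,k(1-t_k)\rangle\quad\mbox{with}\quad-\tfrac13\leq t_k\leq\tfrac12.
\]
Taking for $U$ a short subinterval of an edge, we see that $u$ is locally a geodesic of constant speed there. Since $Z$ is a tree, $u$ maps each entire edge to a geodesic at constant speed.

The edge from $p_k$ to $y_k^+$ is mapped up the ray, with speed
\[
s_k=\sigma_k+2\delta_kt_k.
\]
All other edges at $p_k$ are mapped toward $o$. The edge to $y_k^-$ has speed $\sigma_k(1-t_k)$, and an edge between $p_i$ and $p_j$, with $i<j$, has speed
\[
v_{ij}=\tau_i\left(1-\frac{it_i+jt_j}{i+j}\right).
\]
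Let $s_k'$ be the supremum of the speeds of the edges at $p_k$ which are mapped toward $o$. For $U=B(p_k,1/4)$, distinct points of $\partial U$ are at distance $1/2$, and so
\[
\Lip(u,\partial U)=\tfrac12(s_k+s_k'),\quad\mbox{while}\quad\Lip(u,\bar U)\geq\max\{s_k,s_k'\}.
\]
Therefore $s_k=s_k'$. In particular $s_k\geq\sigma_k(1-t_k)$, which gives $t_k\geq0$ for all $k$. Hence $v_{ij}\leq\tau_i$.

For each residue $c$ modulo $3$, let $m_c:=\liminf t_j$ as $j\to\infty$ with $j\equiv c$. Suppose first that $m_{c+1}=0$. For each fixed $k\equiv c$, the speeds $v_{kj}$ tend to $\tau_k$ along a subsequence of $j$. Thus $s_k\geq\tau_k$, that is, $t_k\geq1/4$. Hence $m_c>0$.

Suppose instead that $m_{c+1}>0$. If $k\equiv c$ is large, then for every $j>k$ with $j\equiv c+1$ we have $t_j\geq m_{c+1}/2$, and so
\[
v_{kj}\leq1-\tfrac14m_{c+1}\leq\sigma_k.
\]
The edges from $p_i$ with $i<k$ have speed at most $\tau_{k-1}<\sigma_k$, and the edge to $y_k^-$ has speed at most $\sigma_k$. Thus $s_k\leq\sigma_k$, that is, $t_k=0$. Hence $m_c=0$.

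We have shown that $m_c=0$ if and only if $m_{c+1}>0$. This is impossible on a cycle of length three.
\end{proof}

\section{Open problems}\label{sec:seven}

We close with three questions which our arguments do not decide. The first concerns the gap between Theorems \ref{thm:trees} and \ref{thm:nonuniqueness}.

\begin{openproblem}
For which complete $\R$-trees does every bounded Lipschitz map have only one AMLE? Is a bounded copy of the infinite binary tree the only obstruction?
\end{openproblem}

When $X=[0,1]$ and $Y=\{0,1\}$, infinity harmonic extensions are the straight geodesics of Descombes and Lang \cite{DL}. They showed that these are determined by their endpoints if $Z$ has finite combinatorial dimension, but not in general.

\begin{openproblem}
Does Theorem \ref{thm:comparison} hold for every injective space of finite combinatorial dimension?
\end{openproblem}

The graph in Theorem \ref{thm:nonexistence} has vertices of infinite degree.

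\begin{openproblem}
If $X=\R^n$ and $Z$ is injective, does every Lipschitz map $g:Y\to Z$, bounded or not, have an AMLE?
\end{openproblem}

Finally, Euclidean spaces of dimension at least two are not injective, and our existence theorem says nothing about them as targets.

\end{document}
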